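\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Err}{\operatorname{Err}}
\def\pa{\partial}
\def\na{\nabla}
\def\eps{\varepsilon}
\def\div{\operatorname{div}}

\title{Capillary drops and the free boundary Euler equations as the singular limit of van der Waals--Korteweg fluids}
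\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the sharp interface limit of an inviscid compressible fluid held together by cohesive forces. Three models are treated: the Euler equations with a short-range nonlocal attraction, the Euler--Korteweg system, and the cubic--quintic nonlinear Schr\"odinger equation. We prove that solutions with well-prepared data converge to the solution of the incompressible free boundary Euler equations with surface tension, for as long as the latter is smooth. The result holds in every dimension $d\geq2$, allows vorticity, applies to weak solutions and gives an algebraic rate. The convergence of the energy is proved, not assumed.

We start from the representation of a nonlocal energy, and of the corresponding force, in Allen--Cahn form, which Jang and Mellet used to pass from Keller--Segel systems to Hele--Shaw flows. With inertia in place of friction, no dissipation is available to restore the transition layer when the flow stretches it. We show that the momentum equation does this on average in time, by testing it against a vector field built from the solution itself.
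\end{abstract}

\noindent\textbf{MSC codes.} 35Q35, 35B25, 35R35, 35Q55, 76B45.

\section{Introduction}

\subsection{The van der Waals--Korteweg models}
In the theory of van der Waals \cite{vdW} and Korteweg \cite{Kor}, a liquid drop has no boundary. Its density $\rho\geq0$ falls from the bulk value across a layer of thickness $\eps$, and $\rho$ and the velocity $u$ solve
\begin{equation}\label{eq:model}
\begin{cases}
\pa_t\rho+\div(\rho u)=0,\\
\pa_t(\rho u)+\div(\rho u\otimes u)=-\rho\na\dfrac{\delta\cE^\eps}{\delta\rho},
\end{cases}
\end{equation}
for some cohesive energy $\cE^\eps$. It has long been expected that, as $\eps\to0$, the fluid fills a domain $\Omega(t)$ with boundary $\Gamma(t)$ and outer normal $\nu$, and moves according to the Euler equations with the Young--Laplace law:
\begin{equation}\label{eq:limit}
\begin{cases}
\pa_tv+v\cdot\na v+\na p=0,\qquad \div v=0 & \text{in }\Omega(t),\\
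p=\sigma\div_\Gamma\nu & \text{on }\Gamma(t),\\
\Gamma(t)\text{ has normal velocity }v\cdot\nu.
\end{cases}
\end{equation}
The purpose of this paper is to prove this convergence.

We work on a flat torus $\T$ of dimension $d\geq2$ and of arbitrary size. We consider two kinds of energies, both normalized so that the liquid has density $1$. The \emph{nonlocal model} is
\begin{equation}\label{eq:nonlocal}
\cE^\eps(\rho)=\frac1\eps\int_\T f(\rho)+a\rho-\frac12\rho\psi\,dx,\qquad \psi-\eps^2\Delta\psi=\rho,
\end{equation}
with $f(\rho)=\frac{\rho^m}{2(m-1)}$ and $a=\frac{m-2}{2(m-1)}$. The force in \eqref{eq:model} is then $\eps^{-1}(\rho\na\psi-\frac12\na\rho^m)$: an attraction of range $\eps$ opposed by a pressure. The \emph{local models} are
\begin{equation}\label{eq:local}
\cE^\eps(\rho)=\int_\T\frac1\eps W(\rho)+\frac\eps2|\na\psi|^2\,dx,\qquad\psi=\rho^{1/n},\qquad n\in\{1,2\}.
\end{equation}
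The case $n=1$ is the Euler--Korteweg system with constant capillarity. The case $n=2$ is the hydrodynamic form of the Schr\"odinger equation
\begin{equation}\label{eq:NLS}
i\sqrt\eps\,\pa_t\Psi=-\frac\eps2\Delta\Psi+\frac1\eps W'(|\Psi|^2)\Psi .
\end{equation}

In all cases the force equals $\div\Pi$, where $\Pi=\Pi_0\,\Id-\eps\na\psi\otimes\na\psi$ and
\begin{equation}\label{eq:Pi}
\Pi_0=\begin{cases}
\dfrac{\psi^2-\rho^m}{2\eps}+\dfrac\eps2|\na\psi|^2 & \text{for \eqref{eq:nonlocal}},\\[8pt]
\dfrac{W(\rho)-\rho W'(\rho)}{\eps}+\dfrac{\eps}{2n}\Delta(\psi^2)+\eps\Big(\dfrac12-\dfrac1n\Big)|\na\psi|^2 & \text{for \eqref{eq:local}}.
\end{cases}
\end{equation}
This stress is a well-defined distribution whenever $\cE^\eps(\rho)<\infty$.

\subsection{Main Assumptions}
We make one assumption on the energy and one on the limiting flow.

\medskip
\noindent\textbf{(A1)} In \eqref{eq:nonlocal}, $m>2$. In \eqref{eq:local}, $W$ is a polynomial which is positive on $(0,1)\cup(1,\infty)$, and vanishes to order exactly $2$ at $1$ and to order exactly $2/n$ at $0$.

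\medskip
The standard examples are $W=\frac12\rho^2(1-\rho)^2$ for $n=1$, and $W=\frac12\rho(1-\rho)^2$ for $n=2$. The second makes \eqref{eq:NLS} the cubic--quintic equation. The surface tension is
\begin{equation}\label{eq:sigma}
\sigma:=\int_0^1\sqrt{2h(\psi)}\,d\psi,\qquad
h(\psi):=\begin{cases}\frac12\psi^2-f^*(\psi-a)&\text{for \eqref{eq:nonlocal}},\\ W(\psi^n)&\text{for \eqref{eq:local}},\end{cases}
\end{equation}
where $f^*(b)=\sup_{\rho\geq0}\{b\rho-f(\rho)\}$ is the Legendre transform of $f$.

\medskip
\noindent\textbf{(A2)} $(\Omega,v,p)$ solves \eqref{eq:limit} on $[0,T]$ with this $\sigma$, and is smooth in space and time up to the boundary. The set $\T\setminus\overline{\Omega(t)}$ is connected.

\medskip
For the local well-posedness of \eqref{eq:limit} see \cite{BG,CS,SZ}. Assumption (A2) covers finitely many drops without cavities in $\R^d$ (take $\T$ large), as well as periodic capillary waves on a liquid layer.

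We fix smooth extensions of $p$ and $v$ to $\T\times[0,T]$ such that
\[
\div v=0\quad\text{in all of }\T .
\]
Connectedness is used only here. The divergence of any smooth extension of $v$ is supported in $\T\setminus\Omega(t)$ and has zero mean. It can be removed with the Bogovski\u{\i} operator of that domain, after pulling back to $t=0$ by the Piola transform.

\subsection{Main results}
Solutions of \eqref{eq:model} need not remain smooth, so we use a weak notion of solution modeled on \cite{BFH}. Write $J=\rho u$ and
\[
\mathsf E(\rho,J):=\int_\T\frac{|J|^2}{2\rho}\,dx+\cE^\eps(\rho).
\]
Fix $c_0>0$. A pair $(\rho,J)$ with $\rho\geq0$, weakly continuous from $[0,T]$ to $L^1$, is a \emph{dissipative solution} with extra stress $V\in L^1(\T\times(0,T))^{d\times d}$ if there is a weakly-$*$ measurable family of matrix-valued measures $R(t)$ such that
\begin{align}
\Big[\int_\T\rho\, b\Big]_{t_1}^{t_2}&=\int_{t_1}^{t_2}\!\!\int_\T\rho\,\pa_tb+J\cdot\na b,\label{eq:weak1}\\
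\Big[\int_\T J\cdot X\Big]_{t_1}^{t_2}&=\int_{t_1}^{t_2}\Big(\int_\T J\cdot\pa_tX+(\rho u\otimes u+R+V):\na X\Big)-\langle\Pi,\na X\rangle\,dt\label{eq:weak2}
\end{align}
for all smooth $b,X$ and all $t_1\leq t_2$, and
\begin{equation}\label{eq:energy}
\mathsf E(\rho(t),J(t))+c_0\|R(t)\|\leq\mathsf E(\rho(0),J(0))<\infty\qquad\text{for a.e. }t.
\end{equation}
Here $\|R\|$ is the total mass. Classical solutions of \eqref{eq:model}, and weak solutions satisfying the energy inequality, are dissipative solutions with $R=V=0$. For a suitable $c_0$ independent of $\eps$, dissipative solutions with $V=0$ exist for all times (Appendix \ref{app:existence}). The term $V$ allows for viscosity.

We measure the distance to the limit by
\[
\Err(t):=\int_\T\rho|u-v|^2dx+\|\rho-\one_{\Omega(t)}\|_{L^1}+\big|\cE^\eps(\rho)-\sigma\cH^{d-1}(\Gamma(t))\big|.
\]

\begin{theorem}\label{thm:main}
Assume (A1) and (A2). There are $C$ and $\gamma>0$, depending only on the model, on $c_0$ and on the limiting flow, with the following property. For every $\eps\in(0,1)$, every dissipative solution with $\Err(0)\leq1$ satisfies
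\[
\Err(t)+\|R(t)\|\leq C\big(\Err(0)+\eps+\|V\|_{L^1}\big)^\gamma\qquad\text{for a.e. }t\in[0,T].
\]
\end{theorem}

Initial data with $\Err(0)\leq C\sqrt\eps$ always exist (Appendix \ref{app:data}). No condition is imposed on the initial layer beyond its energy. The theorem also covers Navier--Stokes--Korteweg systems with constant viscosities of size $\bar\nu\to0$, since the energy inequality then gives $\|V\|_{L^1}\leq C\sqrt{\bar\nu}$. No relation between $\bar\nu$ and $\eps$ is needed.

Our second result is the consequence for the cubic--quintic equation. Let $\tilde s$ be a smooth function on $\T$ which is negative in $\Omega(0)$, positive outside $\overline{\Omega(0)}$, and equal to the signed distance near $\Gamma(0)$.

\begin{theorem}\label{thm:NLS}
Let $d\in\{2,3\}$ and $W=\frac12\rho(1-\rho)^2$. Assume (A2) with $\sigma=\frac14$, and suppose that $v(\cdot,0)=\na\varphi$ in $\Omega(0)$ for some $\varphi\in C^\infty(\T)$. Let $\Psi^\eps\in C([0,T];H^2(\T))$ solve \eqref{eq:NLS} with
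\[
\Psi^\eps(\cdot,0)=\big(1+e^{2\tilde s/\eps}\big)^{-1/2}e^{i\varphi/\sqrt\eps}.
\]
Then, for some $C$ and $\gamma>0$ independent of $\eps$, and for all $t\in[0,T]$,
\[
\big\||\Psi^\eps|^2-\one_{\Omega(t)}\big\|_{L^1}+\big\|\sqrt\eps\operatorname{Im}(\overline{\Psi^\eps}\na\Psi^\eps)-\one_{\Omega(t)}v\big\|_{L^1}\leq C\eps^\gamma .
\]
\end{theorem}

For the global well-posedness of this equation see \cite{Bou} when $d=2$ and \cite{LYYZ} when $d=3$.

The exponent $\gamma$ given by the proof deteriorates as $T$ grows, and we do not expect it to be optimal. We do not treat a vapor of positive density, a fixed positive viscosity, or times beyond a singularity of \eqref{eq:limit}.

\section{Motivations and related works}

\subsection{Large drops of a cohesive fluid}
The change of variables $x=\eps x'$, $t=\eps^{3/2}t'$, $u=\eps^{-1/2}u'$ turns each of our models into the same model with $\eps=1$. Our theorems thus concern one fixed equation. They describe drops of diameter $\eps^{-1}$ over times of order $\eps^{-3/2}$, which is the period of their capillary oscillations. The Mach number is of order $\sqrt\eps$, so the incompressible limit and the sharp interface limit occur together.

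The nonlocal model is of the type proposed by Rohde \cite{Roh} for liquid--vapor flows. Closely related systems describe chemotaxis with inertia \cite{Gam}. The cubic--quintic equation is a standard model for self-bound superfluids and self-trapped light. Its solutions have been observed numerically to behave like liquid drops with surface tension \cite{JR,NMT}, and Theorem \ref{thm:NLS} makes this analogy precise.

\subsection{From Hele--Shaw flow to flows with inertia}\label{sec:strategy}
Jang and Mellet \cite{JM}, extending the one-species works \cite{KMW,Mel}, study the Wasserstein gradient flow of a multispecies version of \eqref{eq:nonlocal}. They regard the potential $\psi$ as an independent unknown and eliminate $\rho$ by a Legendre transform. This bounds $\cE^\eps$ from below by an Allen--Cahn energy of $\psi$ with the potential $h$. It also expresses the force, up to a gradient, through the Allen--Cahn stress of $\psi$. Assuming convergence of the energy, they derive a Hele--Shaw flow with surface tension.

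This idea is the basis of the present paper. We also keep track of the gap $D\geq0$ in their lower bound. It turns out that the whole stress, including the gradient part, depends on $\rho$ only through $\psi$ and $D$ (Proposition \ref{prop:stress}). The nonlocal and local models then take the same form, and we compare them with \eqref{eq:limit} by a relative energy. The absence of dissipation causes two difficulties.

\medskip
(I) The relative energy whose derivative can be estimated contains a volume term without a sign. We absorb it with an interpolation inequality valid for all sets of finite perimeter (Lemma \ref{lem:interp}).

\medskip
(II) A divergence-free flow which stretches the interface also thins the layer. This produces a term which is linear in the deviation from the optimal profile, while the relative energy is quadratic in it. We show that this term is, up to quadratic errors, the work of the stress along a vector field of size about $\eps$. The momentum equation then controls its time integral (Proposition \ref{prop:equi}). The field must follow the actual layer, whose position is not known to within $\eps$, so it is constructed from $\rho$. The estimate loses a logarithm, which we handle by an iteration of Yudovich type \cite{Yud}.

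\subsection{Brief review of the literature}
Sharp interface limits of Korteweg fluids have been derived by formal asymptotics, see \cite{AMW,DGKR}. Equilibria are treated rigorously in \cite{HKK}, and ground states of large mass for the cubic--quintic equation in \cite{KOPV,LRN}. The closest time-dependent result is due to Abels, Daube, Kraus and Kr\"oner \cite{ADKK}. It concerns the Navier--Stokes--Korteweg system with fixed viscosity and, like \cite{JM}, assumes convergence of the energy. We know of no earlier derivation of \eqref{eq:limit} from any of the three models, even under such an assumption.

The relative energy method goes back to Dafermos \cite{Daf}, and was applied to incompressible limits by Brenier \cite{Bre}. For Korteweg fluids it is developed in \cite{GLT}. Nonconvex potentials are allowed in \cite{GT}, at fixed capillarity. The interface functional that we use is that of Fischer and Hensel \cite{FH}, who proved weak--strong uniqueness for two \emph{viscous} fluids with surface tension. Its diffuse version is due to Fischer, Laux and Simon \cite{FLS}. Lemma \ref{lem:interp} is in the spirit of the slicing arguments of \cite{FH} and of the stability estimates in \cite{AFM13}. A Hamiltonian sharp interface limit of a different kind, for wave equations, was obtained by Jerrard \cite{Jer}.

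For incompressible Navier--Stokes/Allen--Cahn systems, convergence is known when the mobility does not vanish too fast, see \cite{AFM24,AFLM} and the references there. In those models the diffusion of the order parameter restores the profile. If it is too weak, the capillary stress of a convected layer can have the wrong limit \cite{Abe}. System \eqref{eq:model} has no such diffusion, and compressibility takes over this role.

\section{Preliminaries}

\subsection{Notations and definitions}
\begin{itemize}
\item Constants $C,c>0$ depend only on the model, on $c_0$, on $T$ and on $(\Omega,v,p)$. The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ refer to such constants. Integrals in $x$ are over $\T$. Functions on $\T$ are identified with periodic functions on $\R^d$, and $K_\eps:=\eps^{-d}K(\cdot/\eps)$ for any kernel $K$.

\item In the nonlocal model we set $n:=1$ and $\alpha:=m-1$. There $\psi=G_\eps*\rho\geq0$, where $G$ is the Green function of $1-\Delta$ on $\R^d$. In the local models we set $\alpha:=1/n$ and $a:=0$. In all cases
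\[
\kappa(\psi):=\alpha(\psi-a).
\]

\item We let $\omega(\psi):=\sqrt{2h(\psi)}$ on $[0,1]$ and $\omega:=0$ on $(1,\infty)$. We put $\Phi(\psi):=\int_0^\psi\omega$ and $\chi:=\Phi(\psi)/\sigma\in[0,1]$. When no argument is shown, $h,h',\kappa,\omega,\omega'$ are evaluated at $\psi(x,t)$.

\item $s(\cdot,t)$ is the signed distance to $\Gamma(t)$, positive outside $\Omega(t)$. It is smooth on $\{|s|<r_0\}$ for some $r_0>0$. We set $\xi:=\zeta(s)\na s$, where $\zeta\in C_c^\infty(-r_0,r_0)$ is nonnegative, $\zeta(0)=1$, and $\zeta$ is chosen so that $|\xi|\leq1-cs^2$ on $\T$.

\item $D_t:=\pa_t+v\cdot\na$ and $U:=u-v$. The symmetric part of $\na v$ is $S$, and
\[
g:=\xi\cdot S\xi,\qquad \eta:=g\xi-2S\xi .
\]

\item $\|\cdot\|_*$ is the norm dual to $C^1(\T)$.
\end{itemize}

\subsection{The double-well structure of the energy}
The first lemma is the one-species case of \cite[Lemmas 3.1 and 4.1]{JM}, with the gap made explicit.

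\begin{lemma}\label{lem:energy}
We have $\cE^\eps(\rho)=\int e\,dx$, where
\[
e:=\frac{h(\psi)+D}{\eps}+\frac\eps2|\na\psi|^2 .
\]
In the local models $D:=0$. In the nonlocal model $D:=f(\rho)+f^*(\psi-a)-\rho(\psi-a)\geq0$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $h\geq0$ vanishes only at $0$ and $1$, and $\omega$ is Lipschitz. On $[0,1]$, $\omega$ is $C^1$, $\omega\asymp\psi(1-\psi)$, and $\kappa\omega'$ is Lipschitz.
\item $|h'|\lesssim\sqrt h$ on $[0,2]$, and $\kappa^2+|\kappa h'|\lesssim h$ on $[2,\infty)$.
\item $(\psi-1)_+^2+\chi(1-\chi)\lesssim h$ and $|\rho-\chi|^2\lesssim h+D$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the local models, $h$ is a polynomial of degree at least $2n+2$ with double zeros at $0$ and $1$, and all claims are immediate.

In the nonlocal model, the identity $\int\psi^2+\eps^2|\na\psi|^2=\int\rho\psi$ gives the formula for $\cE^\eps$. Let $W(\rho):=f(\rho)+a\rho-\frac12\rho^2$. By strict convexity of $\rho^{m-1}$, $W$ is nonnegative and vanishes only at $0$ and $1$. We have
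\begin{equation}\label{eq:hD}
h(\psi)+D=W(\rho)+\tfrac12(\rho-\psi)^2 .
\end{equation}
Also $D\geq0$, with equality exactly when $\rho$ equals
\[
\rho_*(\psi):=\Big(\frac{(\psi-a)_+}{1-a}\Big)^{1/\alpha}.
\]
Hence $h\geq0$ has the same zeros as $W$. Explicitly, $h=\frac12(\psi^2-\rho_*^m)$ and $h'=\psi-\rho_*$. Thus $h$ is $C^1$, is smooth away from $a\in(0,1)$, and grows quadratically, with $h''(0)=1$ and $h''(1)=1-\frac2m>0$. The function $\kappa\rho_*$ is $C^1$, so $\kappa\omega'=\kappa h'/\omega$ is Lipschitz near $a$ as well. These facts give (i)--(iii). For the last bound, use $|\psi-\chi|^2\lesssim h$ and \eqref{eq:hD}.
\end{proof}

\subsection{Connection to the Allen--Cahn stress}
The next identity refines the one in \cite[Section 6.2]{JM}, where the pressure is left as a Lagrange multiplier.

\begin{proposition}\label{prop:stress}
If $\cE^\eps(\rho)<\infty$, then for every vector field $X\in C^2(\T)$,
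\begin{equation}\label{eq:stress}
\langle\Pi,\na X\rangle=\frac1\eps\int\Sigma:\na X-\kappa\,\eps\na\psi\cdot\eps\na\div X\,dx,
\end{equation}
where
\[
\Sigma:=\big(\eps e-(\alpha+1)D-\kappa h'-\alpha|\eps\na\psi|^2\big)\Id-\eps\na\psi\otimes\eps\na\psi .
\]
\end{proposition}

\begin{proof}
Since $\kappa'=\alpha$, one integration by parts reduces the claim to
\begin{equation}\label{eq:Pi0}
\eps\Pi_0=\eps e-(\alpha+1)D-\kappa\,(h'-\eps^2\Delta\psi).
\end{equation}
In the local models this is \eqref{eq:Pi}, because $\kappa h'=\rho W'(\rho)$.

In the nonlocal model, $h'-\eps^2\Delta\psi=\rho-\rho_*$ and $f^*(\psi-a)=\frac{m-1}{m}(\psi-a)\rho_*$. Therefore
\[
(\alpha+1)D+\kappa(\rho-\rho_*)=mf(\rho)-\rho(\psi-a).
\]
Subtracting this from $\eps e=f(\rho)-\rho(\psi-a)+\frac12\psi^2+\frac12|\eps\na\psi|^2$ gives $\eps\Pi_0$.
\end{proof}

\section{The relative energy}
From now on $(\rho,J)$ is a solution as in Theorem \ref{thm:main}, and
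\[
\eps':=\sqrt\eps+\|V\|_{L^1}.
\]
Since $\Err(0)\leq1$, \eqref{eq:energy} and Lemma \ref{lem:energy} give, for a.e. $t$,
\begin{equation}\label{eq:apriori}
\mathsf E+\|R\|+\|\rho\|_{L^2}+\|J\|_{L^1}\lesssim1,\qquad\|\rho-\chi\|_{L^2}+\|\omega\|_{L^2}\lesssim\sqrt\eps .
\end{equation}
In particular the theorem is trivial when $\|V\|_{L^1}\geq1$, so we assume $\eps'\leq2$.

\subsection{Auxiliary results}
The deviation from an optimal layer with normal $\xi$ is measured by
\[
\beta:=\eps\na\psi+\omega\xi,\qquad r:=\tfrac12|\beta|^2+\tfrac12\omega^2(1-|\xi|^2)+h\one_{\{\psi>1\}}+D .
\]
Expanding the square gives
\begin{equation}\label{eq:r}
r=\eps e+\eps\,\xi\cdot\na\Phi(\psi)=\eps e+\omega\,\beta\cdot\xi-\omega^2|\xi|^2 .
\end{equation}
We define
\begin{gather*}
\cK:=\frac12\int\rho|U|^2,\qquad \cI:=\frac1\eps\int r=\cE^\eps(\rho)-\sigma\int\chi\div\xi,\\
\cB:=\int|s|\,|\rho-\one_\Omega|,\qquad\cN:=\|\rho-\one_\Omega\|_*,\qquad \cM:=\cK+\cI+c_0\|R\|+\cN^2,
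\end{gather*}
with the convention $R(0)=0$.

\begin{lemma}\label{lem:aux}
\begin{enumerate}[label=(\roman*)]
\item $|\sigma\div\xi-p|+|\sigma\div\eta-D_tp|\lesssim|s|$, and $|D_tv+\na p|\lesssim s_+$.
\item $\cH^{d-1}(\Gamma)=\int_\Omega\div\xi$ and $\frac{d}{dt}\cH^{d-1}(\Gamma)=\int_\Omega\div\eta$.
\item $\cN(t)^2\lesssim\cN(0)^2+\int_0^t\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\sigma\div\xi-p$ vanishes on $\Gamma$, and $D_tv+\na p$ vanishes in $\Omega$. As $\Gamma$ is transported by $v$, we also have $D_tp=\sigma D_t\div\xi$ on $\Gamma$. It remains to show that $D_t\div\xi=\div\eta$ on $\Gamma$.

Since $\xi-\na s=O(s^2)$, we may replace $\xi$ by $\nu:=\na s$ in this identity. Consider
\[
\mathsf w:=\na(D_ts)-(\nu\cdot S\nu)\nu,\qquad\text{that is,}\qquad \mathsf w_i=D_t\nu_i+\nu_j\pa_iv_j-(\nu\cdot S\nu)\nu_i .
\]
Because $|\nu|=1$, we have $\mathsf w\cdot\nu=0$ near $\Gamma$. Because $D_ts=0$ on $\Gamma$, the vector $\mathsf w$ is parallel to $\nu$ there. Hence $\mathsf w=0$ on $\Gamma$, and so $\div\mathsf w=\pa_\nu(\mathsf w\cdot\nu)=0$ on $\Gamma$. On the other hand, $\div v=0$ implies
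\[
\div D_t\nu=D_t\div\nu+\pa_iv_j\,\pa_j\nu_i=D_t\div\nu+\div(\nu\cdot\na v).
\]
Thus $\div\mathsf w=D_t\div\nu-\div\big((\nu\cdot S\nu)\nu-2S\nu\big)$, as required.

(ii) On $\Gamma$ we have $\xi\cdot\nu=1$ and $\eta\cdot\nu=-\nu\cdot S\nu=\div_\Gamma v$.

(iii) Let $b$ solve $D_tb=0$ with prescribed smooth data at time $t$. Then $\int_\Omega b$ is constant in time, and \eqref{eq:weak1} gives $[\int(\rho-\one_\Omega)b]_0^t=\int_0^t\int\rho U\cdot\na b$. The $C^1$ norms of $b$ at different times are comparable, and $\|\rho U\|_{L^1}^2\lesssim\cK$.
\end{proof}

\subsection{The interpolation inequality}

\begin{lemma}\label{lem:interp}
For every $\delta>0$ there is $C_\delta$ with the following property. Let $t\in[0,T]$, let $E\subset\T$ have finite perimeter and outer normal $\nu_E$, and set $\tau:=(1-\xi\cdot\nu_E)\,\cH^{d-1}\lfloor\pa^*E$. Then
\begin{equation}\label{eq:interp}
\int_{E\triangle\Omega}|s|\,dx\leq\delta\,\tau(\T)+C_\delta\|\one_E-\one_\Omega\|_*^2 .
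\end{equation}
Consequently, after changing $C_\delta$, for $t=0$ and for a.e. $t$,
\begin{equation}\label{eq:B}
\cB\leq\delta\,\cI+C_\delta(\cN^2+\sqrt\eps).
\end{equation}
\end{lemma}

\begin{proof}
We will use the pointwise bound
\begin{equation}\label{eq:tilt}
s^2+|\nu_E-\xi|^2\lesssim1-\xi\cdot\nu_E .
\end{equation}
Put $\mathsf n:=\|\one_E-\one_\Omega\|_*$ and fix a small $l>0$. Only constants with the subscript $l$ depend on $l$. We bound the left side of \eqref{eq:interp} by $Cl\,\tau(\T)+C_l\mathsf n^2$.

\medskip
\noindent\textbf{Step 1:} The region $\{|s|\geq2l\}$.

Cover it, with bounded overlap, by balls $B$ of radius $l^3$ on which $|s|\geq l$. On each ball choose a smooth probability density, compactly supported in $B$ and bounded by $C/|B|$. The function $\one_E-\one_\Omega$ has a fixed sign on $B$, so the corresponding average of $\one_{E\triangle\Omega}$ is at most $C_l\mathsf n$. If one of these averages exceeds $\frac12$, then $\mathsf n\geq c_l$ and \eqref{eq:interp} is trivial. Otherwise the Poincar\'e inequality and \eqref{eq:tilt} give
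\[
|(E\triangle\Omega)\cap B|\lesssim l^3\,\cH^{d-1}(\pa^*E\cap B)\lesssim l\,\tau(B).
\]

\noindent\textbf{Step 2:} The region $\{|s|<2l\}$.

Cover $\Gamma$, with bounded overlap, by geodesic balls $B$ of radius $l$. On the cylinder $\mathsf C=B\times(-2l,2l)$ use normal coordinates, and let $\phi(y,s):=\one_E(y+s\nu(y))$. It suffices to show that
\begin{equation}\label{eq:cyl}
\int_{\mathsf C}|s|\,|\phi-\one_{\{s<0\}}|\,dy\,ds\leq Cl\,\tau(\mathsf C)+C_l\mathsf n^2 .
\end{equation}
The left side is $O(l^{d+1})$. We may therefore assume that $\tau(\mathsf C)\leq c_*l^{d-1}$, where $c_*$ is a small constant independent of $l$.

The measure $(\pa_s\phi)_+$ is carried by the points where $\nu_E\cdot\na s<0$, so its mass is $O(\tau(\mathsf C))$. On each normal segment, the negative variation of $\phi$ exceeds the positive one by at most $1$. Hence
\[
\cH^{d-1}(\pa^*E\cap\mathsf C)\leq\tau(\mathsf C)+C(\pa_s\phi)_-(\mathsf C)\lesssim l^{d-1}.
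\]
With \eqref{eq:tilt} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:tang}
\int_{\mathsf C}|s|\,|\na_y\phi|\lesssim\tau(\mathsf C),\qquad\Big(\int_{\mathsf C}|\na_y\phi|\Big)^2\lesssim l^{d-1}\tau(\mathsf C).
\end{equation}

Let $\bar\phi(s)$ be the average of $\phi(\cdot,s)$ against a smooth probability density, compactly supported in $B$ and bounded by $Cl^{1-d}$. The positive variation of $\bar\phi$ is at most $Cc_*<\frac12$. By the coarea formula, some level in $(\frac14,\frac34)$ is never crossed upwards. The corresponding superlevel set of $\bar\phi$ is $\{s<s_0\}$ for some $s_0\in[-2l,2l]$, and
\[
|\bar\phi-\one_{\{s<s_0\}}|\leq3\min(\bar\phi,1-\bar\phi)\leq3|\phi-\bar\phi| .
\]
The Poincar\'e inequality on $B$ now gives, for a.e. $s$,
\begin{equation}\label{eq:slice}
l^{d-1}|\bar\phi-\one_{\{s<s_0\}}|+\int_B|\phi-\one_{\{s<s_0\}}|\,dy\lesssim l\int_B|\na_y\phi(\cdot,s)| .
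\end{equation}
By \eqref{eq:tang} and \eqref{eq:slice}, the left side of \eqref{eq:cyl} is at most $Cl\,\tau(\mathsf C)+Cl^{d-1}s_0^2$.

To bound $s_0$, take $b\in C_c^\infty((-2l,2l);[0,1])$ equal to $1$ on $[-l,l]$. Then
\[
\frac{|s_0|}{2}\leq\Big|\int b\,(\bar\phi-\one_{\{s<0\}})\,ds\Big|+\int|\bar\phi-\one_{\{s<s_0\}}|\,ds\leq C_l\mathsf n+Cl^{2-d}\int_{\mathsf C}|\na_y\phi| .
\]
By \eqref{eq:tang}, $l^{d-1}s_0^2\leq C_l\mathsf n^2+Cl^2\tau(\mathsf C)$. This proves \eqref{eq:cyl}, and hence \eqref{eq:interp}.

\medskip
\noindent\textbf{Step 3:} Proof of \eqref{eq:B}.

Since $e\geq\sigma|\na\chi|$, we have $\int|\na\chi|+\xi\cdot\na\chi\leq\cI/\sigma$. The coarea formula provides $\theta\in(\frac14,\frac34)$ such that $E=\{\chi>\theta\}$ satisfies $\tau(\T)\leq2\cI/\sigma$. Moreover $|\chi-\one_E|\leq4\chi(1-\chi)\lesssim h$. Thus $\|\rho-\one_E\|_{L^1}\lesssim\sqrt\eps$ by \eqref{eq:apriori}, and \eqref{eq:B} follows from \eqref{eq:interp}.
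\end{proof}

\subsection{The relative energy inequality}
The linear term described in Section \ref{sec:strategy} is
\[
\cQ(t):=\frac1\eps\int_0^t\!\!\int g\,\omega\,\beta\cdot\xi\,dx\,dt'.
\]

\begin{proposition}\label{prop:rel}
For a.e. $t\in[0,T]$,
\[
\cM(t)\lesssim\cM(0)+\eps'+\int_0^t\cM\,dt'+|\cQ(t)| .
\]
\end{proposition}

\begin{proof}
Let
\[
\mathcal F:=\cK+\cE^\eps(\rho)+c_0\|R\|-\sigma\cH^{d-1}(\Gamma)-\int(\rho-\one_\Omega)p .
\]
By \eqref{eq:apriori} and Lemma \ref{lem:aux},
\begin{equation}\label{eq:F}
\mathcal F-(\cK+\cI+c_0\|R\|)=\int(\rho-\one_\Omega)(\sigma\div\xi-p)+O(\sqrt\eps)=O(\cB+\sqrt\eps).
\end{equation}
We combine \eqref{eq:energy}, \eqref{eq:weak2} with $X=v$, \eqref{eq:weak1} with $b=\frac12|v|^2-p$, Lemma \ref{lem:aux}(ii), and $\frac d{dt}\int_\Omega p=\int_\Omega D_tp$. The result is
\begin{align}
\mathcal F(t)-\mathcal F(0)\leq{}&-\int_0^t\!\!\int(\rho U\otimes U+R+V):\na v+\rho U\cdot(D_tv+\na p)\notag\\
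&+\int_0^t\Big(\langle\Pi,\na v\rangle-\sigma\int_\Omega\div\eta-\int(\rho-\one_\Omega)D_tp\Big)dt' .\label{eq:dF}
\end{align}
By Lemma \ref{lem:aux}(i), the first line on the right is at most $C\int_0^t(\cM+\cB)+C\eps'$.

Since $\div v=0$, we have $\langle\Pi,\na v\rangle=-\eps\int\na\psi\cdot S\na\psi$. Inserting $\eps\na\psi=\beta-\omega\xi$ gives the pointwise identity
\[
-\eps\na\psi\cdot S\na\psi=-\eta\cdot\na\Phi(\psi)+\frac1\eps\Big(g\,\omega\,\beta\cdot\xi-\beta\cdot S\beta+g\,\omega^2(1-|\xi|^2)\Big).
\]
Therefore
\[
\langle\Pi,\na v\rangle=\sigma\int\rho\div\eta+\cQ'+O(\cI+\sqrt\eps).
\]
The integrand in the second line of \eqref{eq:dF} thus equals
\[
\cQ'+\int(\rho-\one_\Omega)(\sigma\div\eta-D_tp)+O(\cI+\sqrt\eps)=\cQ'+O(\cI+\cB+\sqrt\eps).
\]
With \eqref{eq:F}, we obtain
\[
(\cK+\cI+c_0\|R\|)(t)\leq C\Big(\cM(0)+\cB(0)+\cB(t)+\eps'+\int_0^t(\cM+\cB)\Big)+\cQ(t).
\]
We apply \eqref{eq:B} with $\delta$ small enough to absorb $\cI(t)$, and conclude with Lemma \ref{lem:aux}(iii).
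\end{proof}

\section{Relaxation of the transition layer}
The Cauchy--Schwarz inequality gives only $|\cQ'|\lesssim\sqrt\cI$, which cannot close a Gronwall argument. In this section we prove the following bound.

\begin{proposition}\label{prop:equi}
For all $L\geq2$ and $0\leq t_1\leq t_2\leq T$,
\[
|\cQ(t_2)-\cQ(t_1)|\leq C\Big(L\int_{t_1}^{t_2}\cM\,dt+e^{-cL}+e^{CL}\eps'\Big),
\]
where the constants do not depend on $L$.
\end{proposition}

\subsection{The optimal profile and its corrector}
Let $\Theta$ solve $\Theta'=-\omega(\Theta)$, with $\Theta(0)=a$ in the nonlocal model and $\Theta(0)=\frac12$ in the local ones. It decreases from $\Theta(-\infty)=1$ to $\Theta(+\infty)=0$, and approaches both limits exponentially. Let $\Lambda$ be the Lipschitz constant of $\omega$. A shift of the variable by $z'$ changes each of $\Theta$, $1-\Theta$ and $|\Theta'|$ by a factor of at most $e^{\Lambda|z'|}$.

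\begin{lemma}\label{lem:corrector}
There are $k,j\in C^1(\R)$ such that
\[
k-j'=1,\qquad\kappa(\Theta)k=\omega(\Theta)j,\qquad|j|\lesssim1+|z|,
\]
and $|k|+|k'|\lesssim\min\{1,(1+|z|)(1-\Theta)\}$. In the nonlocal model, also $|k|+|k'|\lesssim(1+|z|)\Theta$.
\end{lemma}

\begin{proof}
In the local models, take
\[
j(z)=\Theta(z)^{-n}\int_z^\infty\Theta^n,\qquad k=nj\,\frac{\omega(\Theta)}{\Theta}.
\]
The two identities follow by differentiation. For $z\geq0$ we have $\Theta'/\Theta\leq-c$, so $j\lesssim1$. For $z\leq0$ we have $\Theta\geq\frac12$, so $j\lesssim1+|z|$. The function $\omega(\psi)/\psi$ is smooth on $[0,1]$ and vanishes at $1$. Hence $k$ and $j'$ are bounded, and $|k|+|k'|\lesssim(1+j)(1-\Theta)$.

In the nonlocal model, take
\[
j(z)=|\Theta(z)-a|^{-1/\alpha}\int_z^0|\Theta-a|^{1/\alpha},\qquad k=\frac{\omega(\Theta)j}{\kappa(\Theta)}.
\]
The identities hold for $z\neq0$, and $|j|\leq|z|$ by monotonicity of $\Theta$. Write $a-\Theta(z)=zb(z)$, where $b(z)=\int_0^1\omega(\Theta(\theta z))\,d\theta$ is positive and $C^1$. Then
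\[
-\frac{j(z)}{z}=\int_0^1\Big(\frac{\theta\, b(\theta z)}{b(z)}\Big)^{1/\alpha}d\theta,\qquad k(z)=-\frac{j(z)}{z}\,\frac{\omega(\Theta(z))}{\alpha b(z)},
\]
so $j$ and $k$ are $C^1$ across $0$. For $|z|\geq1$ we have $|\kappa(\Theta)|\geq c$, and therefore $|k|+|k'|\lesssim|z|\,\omega(\Theta)$.
\end{proof}

Let $\theta_L$ be a smooth cutoff, equal to $1$ on $[-L,L]$ and supported in $[-L-1,L+1]$, with $0\leq\theta_L\leq1$ and $|\theta_L'|\leq2$. Set $k_L:=\theta_Lk$. Differentiating $\kappa(\Theta)k_L=\omega(\Theta)\theta_Lj$ gives
\begin{equation}\label{eq:ode}
\big[(1+\alpha)\omega-\kappa\omega'\big](\Theta)\,k_L-\kappa(\Theta)\,k_L'=\omega(\Theta)\,(\theta_L-\theta_L'j).
\end{equation}

\subsection{A distance function attached to the solution}
Let $\lambda:=2\Lambda+1$ and $\langle y\rangle:=(1+|y|^2)^{1/2}$. Let $K$ and $\tilde K$ be the probability densities on $\R^d$ proportional to $e^{-\lambda\langle y\rangle}$ and $e^{-2\lambda\langle y\rangle}$. Every derivative of either kernel is bounded by a multiple of that kernel, and $\tilde K*K\lesssim K$. Define
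\[
w_1:=K_\eps*\psi^n,\qquad w_2:=\min(w_1,1),\qquad w:=\tilde K_\eps*w_2\in[0,1].
\]
The first average is linear in $\rho$, so the continuity equation controls its time derivative. The truncation and the second average ensure that
\begin{equation}\label{eq:dw}
|\eps\na w|+|\eps^2\na^2w|\lesssim\min(w,1-w).
\end{equation}

For a planar optimal layer, these operations produce the profile
\[
w_0(z):=\int_{\R^d}(\tilde K*K)(y)\,\Theta^n(z+y_1)\,dy,
\]
which is a smooth decreasing bijection from $\R$ to $(0,1)$. The shift property of $\Theta$ and $\lambda>n\Lambda$ give
\begin{equation}\label{eq:w0}
\begin{gathered}
w_0\asymp\Theta^n,\qquad1-w_0\asymp1-\Theta,\qquad|w_0'|\asymp\Theta^{n-1}\omega(\Theta)\asymp w_0(1-w_0),\\
|w_0''|+|w_0'''|\lesssim|w_0'| .
\end{gathered}
\end{equation}
For the last bound, move the extra derivatives onto the kernel. We set
\[
Z:=w_0^{-1}(w)\in[-\infty,\infty],\qquad N:=\eps\na Z .
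\]
The function $\eps Z$ plays the role of the signed distance to the layer of $\rho$. Where $Z$ is finite,
\begin{equation}\label{eq:dZ}
N=\frac{\eps\na w}{w_0'(Z)},\qquad\eps^2\na^2Z=\frac{\eps^2\na^2w-w_0''(Z)N\otimes N}{w_0'(Z)},\qquad|N|+|\eps^2\na^2Z|\lesssim1,
\end{equation}
by \eqref{eq:dw} and \eqref{eq:w0}. Any expression with a factor $k_L(Z)$ or $k_L'(Z)$ is understood to vanish where $Z=\pm\infty$.

We next compare $\psi$, near each point $x$, with the planar layer which takes the same value at $x$. Let $z(x):=\Theta^{-1}(\min(\psi(x),1))\in[-\infty,\infty]$. Let $\hat\xi(x)$ be a measurable unit vector field with $\xi=|\xi|\hat\xi$. Define
\[
A(x):=\Big(\int_{\R^d}K(y)\,\big|\psi(x+\eps y)-\Theta\big(z(x)+y\cdot\hat\xi(x)\big)\big|^2dy\Big)^{1/2}+\sqrt{r(x)}+\eps\,\omega(\psi(x)).
\]

\begin{lemma}\label{lem:Z}
There is $c_1\in(0,1)$ such that, for a.e. $t$, the following hold.
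\begin{enumerate}[label=(\roman*)]
\item $\eps^{-1}\int A^2dx\lesssim\cI+\eps^2$.
\item At points where $A<c_1\omega$, the numbers $z$ and $Z$ are finite, $|Z-z|\leq1$, and
\[
|Z-z|+|N-\hat\xi|+|\eps^2\na^2Z|+|\xi-\hat\xi|+\eps\lesssim A/\omega .
\]
\item At points where $\psi\leq2$, we have $|\kappa|\,\big(|k_L(Z)|+|k_L'(Z)|\big)\lesssim L(\omega+A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $x_\theta=x+\eps\theta y$. For a.e. $(x,y)$, the function $\theta\mapsto\psi(x_\theta)$ is absolutely continuous and
\[
\frac{d}{d\theta}\psi(x_\theta)+(y\cdot\hat\xi(x))\,\omega(\psi(x_\theta))=y\cdot\Big(\beta(x_\theta)+\omega(\psi(x_\theta))\big(\hat\xi(x)-\xi(x_\theta)\big)\Big).
\]
For $\theta\in[0,1]$ we have $|\hat\xi(x)-\xi(x_\theta)|\leq1-|\xi(x_\theta)|+C\eps|y|$. Also $\omega(1-|\xi|)\leq\sqrt{2r}$. The right side is therefore $O\big(\langle y\rangle^2(\sqrt r+\eps\omega)(x_\theta)\big)$.

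The function $\theta\mapsto\Theta(z(x)+\theta y\cdot\hat\xi(x))$ solves the same equation with zero right side. The initial values differ by $(\psi(x)-1)_+\lesssim\sqrt{r(x)}$. Gronwall's lemma gives
\[
|\psi(x+\eps y)-\Theta(z+y\cdot\hat\xi)|\lesssim\langle y\rangle^2e^{\Lambda|y|}\Big(\sqrt{r(x)}+\int_0^1(\sqrt r+\eps\omega)(x_\theta)\,d\theta\Big).
\]
We square and integrate against $K(y)\,dy\,dx$. Since $\lambda>2\Lambda$, we get $\int A^2\lesssim\int r+\eps^2\int\omega^2$, and (i) follows from \eqref{eq:apriori}.

(ii) Fix $x$. Apply the operations defining $w$ to the function $x'\mapsto\Theta(z+(x'-x)\cdot\hat\xi/\eps)$. The kernels are radial and the truncation is inactive, so the result is $w_0(z+(x'-x)\cdot\hat\xi/\eps)$. The truncation is $1$-Lipschitz. Hence, at the point $x$,
\begin{align}
&|w-w_0(z)|+|\eps\na w-w_0'(z)\hat\xi|+|\eps^2\na^2w-w_0''(z)\hat\xi\otimes\hat\xi|\notag\\
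&\qquad\lesssim\int K(y)\,|\psi^n(x+\eps y)-\Theta^n(z+y\cdot\hat\xi)|\,dy\lesssim A\,(\Theta(z)+A)^{n-1}.\label{eq:close}
\end{align}
If $A<c_1\omega$, then $0<\psi<1$ and $\psi=\Theta(z)$. By \eqref{eq:w0}, the right side of \eqref{eq:close} is then $O(|w_0'(z)|A/\omega)$. Moreover $|w_0'|\asymp|w_0'(z)|$ on $[z-1,z+1]$. For $c_1$ small this yields $|Z-z|\leq CA/\omega\leq1$. By \eqref{eq:w0} again,
\[
|w_0'(Z)-w_0'(z)|+|w_0''(Z)-w_0''(z)|\lesssim|w_0'(z)|A/\omega .
\]
Inserting these bounds in \eqref{eq:dZ} gives the estimates for $N$ and $\na^2Z$. Finally, $\omega(1-|\xi|+\eps)\lesssim A$ by the definition of $A$.

(iii) The left side is bounded, so we may assume $A\leq1$. Suppose first that $\psi\geq\frac12$. Then Lemma \ref{lem:corrector}, \eqref{eq:w0} and \eqref{eq:close} give
\[
|k_L(Z)|+|k_L'(Z)|\lesssim L(1-w)\lesssim L(1-w_0(z)+A)\lesssim L(\omega+A).
\]
Suppose now that $\psi\leq\frac12$. In the local models, $|\kappa|\lesssim\omega$. In the nonlocal model, the same three facts give $|k_L(Z)|+|k_L'(Z)|\lesssim Lw\lesssim L(\omega+A)$.
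\end{proof}

\subsection{Testing the momentum equation: Proof of Proposition \ref{prop:equi}}
Let $Y(z):=\int_0^zk_L$ and $F:=Y\circ w_0^{-1}$. Then $F\in C^2([0,1])$, and $F$ is constant near both endpoints. Our test field is
\[
X:=\eps\,Y(Z)\,g\xi=\eps F(w)\,g\xi .
\]
Set $q:=k_L(Z)\,\xi\cdot N$. From $|Y|\lesssim L$ and \eqref{eq:dZ} we get
\begin{equation}\label{eq:X}
|X|\lesssim\eps L,\qquad\na X=g\,k_L(Z)\,\xi\otimes N+O(\eps L),\qquad\eps\na\div X=g\,\eps\na q+O(\eps L),
\end{equation}
and
\begin{equation}\label{eq:q}
\eps\na q=k_L'(Z)(\xi\cdot N)N+k_L(Z)\big(\eps^2\na^2Z\,\xi+O(\eps)\big),\qquad|q|+|\eps\na q|\lesssim|k_L(Z)|+|k_L'(Z)|\lesssim1 .
\end{equation}

\medskip
\noindent\textbf{Step 1:} The inertial terms. We claim that
\begin{equation}\label{eq:inertia}
\Big|\int_{t_1}^{t_2}\langle\Pi,\na X\rangle\,dt\Big|\lesssim L\int_{t_1}^{t_2}\cM\,dt+e^{CL}\eps' .
\end{equation}

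We have $w_1=H_\eps*\rho$, with $H=K$ in the local models and $H=K*G$ in the nonlocal one. In both cases $H$ is a probability density with finite first moment, $|\na H|\leq\lambda H$ and $K\lesssim H$. If $\rho\equiv0$ then $\Pi=0$, so we may assume $w_1>0$. By \eqref{eq:weak1},
\begin{equation}\label{eq:Dtw1}
D_tw_1(x)=\int_{\R^d}\na H_\eps(x-x')\cdot\big(v(x)-v(x')-U(x')\big)\rho(x')\,dx' .
\end{equation}
In particular, for fixed $\eps$ and $L$, the field $X$ is Lipschitz in $(x,t)$ and belongs to $C([0,T];C^2)$. By mollification, it is admissible in \eqref{eq:weak2}, and $b=v\cdot X$ is admissible in \eqref{eq:weak1}. Subtracting the two identities gives
\begin{align*}
\int_{t_1}^{t_2}\langle\Pi,\na X\rangle\,dt={}&-\Big[\int\rho U\cdot X\Big]_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int\rho X\cdot(D_tv+U\cdot\na v)\\
&+\int_{t_1}^{t_2}\!\!\int(\rho U\otimes U+R+V):\na X+\int_{t_1}^{t_2}\!\!\int\rho U\cdot D_tX .
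\end{align*}
By weak continuity, $\|\rho U\|_{L^1}\lesssim1$ at every time. So by \eqref{eq:X} the first line is $O(\eps L)$, and the third term is $O(L\int\cM+L\eps')$. Since $|D_tX|\lesssim\eps L+|F'(w)|\,\eps|D_tw|$, it remains to prove
\begin{equation}\label{eq:Dt}
\int\rho|U|\,|F'(w)|\,\eps|D_tw|\,dx\lesssim L\cK+e^{CL}\eps .
\end{equation}

Lemma \ref{lem:corrector} and \eqref{eq:w0} give
\[
|F'(w)|=\frac{|k_L(Z)|}{|w_0'(Z)|}\lesssim\min\Big\{\frac Lw,\;e^{CL}\Big\}.
\]
Let $\mathsf f:=H_\eps*(\rho|U|)$. The Cauchy--Schwarz inequality gives $\mathsf f^2\leq w_1\,H_\eps*(\rho|U|^2)$, so
\begin{equation}\label{eq:ff}
\int\frac{\mathsf f^2}{w_1}\,dx\leq2\cK .
\end{equation}
By \eqref{eq:Dtw1}, $\eps|D_tw_1|\lesssim\mathsf f+\eps\,\mathsf c$, where $\mathsf c:=(|\cdot|H)_\eps*\rho$ is bounded in $L^2$. Since $|\na w_2|\lesssim1/\eps$ and $v$ is Lipschitz, $D_tw=\tilde K_\eps*D_tw_2+O(1)$. Therefore
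\[
\eps|D_tw|\lesssim\tilde K_\eps*\big(\one_{\{w_1<1\}}(\mathsf f+\eps\,\mathsf c)\big)+\eps .
\]

The last term contributes $O(e^{CL}\eps)$ to \eqref{eq:Dt}. The term with $\mathsf c$ contributes at most $Ce^{CL}\eps\int_{\{w_1<1\}}\mathsf c\,\mathsf f$, which is $O(e^{CL}\eps)$ by \eqref{eq:ff}. For the term with $\mathsf f$, note that $\log w_2$ is $(\lambda/\eps)$-Lipschitz. Hence $w(x)\gtrsim w_2(x)\geq e^{-\lambda|x-x'|/\eps}w_2(x')$, and so
\[
\frac{\tilde K_\eps(x-x')}{w(x)}\lesssim\frac{H_\eps(x-x')}{w_1(x')}\qquad\text{whenever }w_1(x')<1 .
\]
By Fubini's theorem, this term contributes at most $CL\int\mathsf f^2/w_1\lesssim L\cK$. This proves \eqref{eq:Dt} and \eqref{eq:inertia}.

\medskip
\noindent\textbf{Step 2:} Expansion of the stress.

By Lemma \ref{lem:energy}(ii), $|\Sigma|+|\kappa||\eps\na\psi|\lesssim\eps e+\sqrt{\eps e}$. The $O(\eps L)$ terms of \eqref{eq:X} therefore contribute $O(L\sqrt\eps)$ to \eqref{eq:stress}, and
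\[
\langle\Pi,\na X\rangle=\frac1\eps\int g\Big(k_L(Z)\,\xi\cdot\Sigma N-\kappa\,\beta\cdot\eps\na q+\kappa\omega\,\xi\cdot\eps\na q\Big)dx+O(L\sqrt\eps).
\]
We integrate the third term by parts. When the derivative falls on $g\xi$, the result is $O(\int\omega)=O(\sqrt\eps)$. Thus $\langle\Pi,\na X\rangle=\eps^{-1}\int g\,I\,dx+O(L\sqrt\eps)$, where
\[
I:=k_L(Z)\,\xi\cdot\Sigma N-\kappa\,\beta\cdot\eps\na q-q\,(\alpha\omega+\kappa\omega')(\beta\cdot\xi-\omega|\xi|^2).
\]
From \eqref{eq:r} and $\eps\na\psi=\beta-\omega\xi$ we have
\begin{align*}
q\,\eps e-k_L(Z)(\xi\cdot\eps\na\psi)(N\cdot\eps\na\psi)&=k_L(Z)\,\omega|\xi|^2\,\beta\cdot N+O(r),\\
|\eps\na\psi|^2&=\omega^2|\xi|^2-2\omega\,\beta\cdot\xi+O(r).
\end{align*}
Also $D\leq r$ and $h'=\omega\omega'+h'\one_{\{\psi>1\}}$. Inserting these in $I$, we obtain
\begin{equation}\label{eq:I}
I=\beta\cdot M-q\,\kappa\omega\omega'(1-|\xi|^2)-q\,\kappa h'\one_{\{\psi>1\}}+O(r),
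\end{equation}
with
\[
M:=k_L(Z)\,\omega|\xi|^2N+q\,(\alpha\omega-\kappa\omega')\,\xi-\kappa\,\eps\na q .
\]
Where $\psi\leq2$, Lemma \ref{lem:Z}(iii) gives $|q\kappa|\lesssim L(\omega+A)$. So the second term of \eqref{eq:I} is $O(LA^2)$. The same holds for the third term: on $\{1<\psi\leq2\}$ we have $\omega=0$ and $|h'|\lesssim\sqrt r$, while on $\{\psi>2\}$ we have $|\kappa h'|\lesssim r$. Hence
\begin{equation}\label{eq:I2}
I=\beta\cdot M+O(LA^2).
\end{equation}

\medskip
\noindent\textbf{Step 3:} Identification of $M$. Let $\omega_L:=\omega\one_{\{|z|>L-1\}}$. We claim that
\begin{equation}\label{eq:M}
|M-\omega\xi|\lesssim L(A+\omega_L).
\end{equation}

If $\psi>2$, then $\omega=0$ and $|M|\lesssim|\kappa|\lesssim\sqrt r\leq A$. If $\psi\leq2$ and $A\geq c_1\omega$, then $|M|+\omega\lesssim L(\omega+A)\lesssim LA$, by \eqref{eq:q} and Lemma \ref{lem:Z}(iii).

Suppose finally that $A<c_1\omega$. Lemma \ref{lem:Z}(iii) gives $(\omega+|\kappa|)(|k_L(Z)|+|k_L'(Z)|)\lesssim L\omega$. Together with Lemma \ref{lem:Z}(ii) and \eqref{eq:q}, this yields
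\[
M=\Big(\big[(1+\alpha)\omega-\kappa\omega'\big](\psi)\,k_L(Z)-\kappa(\psi)\,k_L'(Z)\Big)\hat\xi+O(LA).
\]
We have $|\psi-\Theta(Z)|\lesssim\omega|z-Z|\lesssim A$, and the functions $\omega$, $\kappa$, $\kappa\omega'$ are Lipschitz on $[0,1]$. We may therefore replace $\psi$ by $\Theta(Z)$ and use \eqref{eq:ode}:
\[
M=\omega(\Theta(Z))\,(\theta_L-\theta_L'j)(Z)\,\hat\xi+O(LA).
\]
Here $\omega(\Theta(Z))\hat\xi=\omega\xi+O(A)$. The factor $(\theta_L-\theta_L'j)(Z)$ equals $1$ if $|z|\leq L-1$, and is $O(L)$ in any case. This proves \eqref{eq:M}.

\medskip
\noindent\textbf{Step 4:} The tails of the profile.

The function $\omega_L$ depends only on $\psi$. Its primitive $\Phi_L(\psi)=\int_0^\psi\omega_L$ is $O(e^{-cL})$, because $\Theta$ converges exponentially. We have
\[
\omega_L^2=\omega_L^2(1-|\xi|^2)+\omega_L\,\beta\cdot\xi-\eps\,\xi\cdot\na\Phi_L(\psi)\leq\tfrac12\omega_L^2+Cr-\eps\,\xi\cdot\na\Phi_L(\psi).
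\]
Integrating by parts gives $\eps^{-1}\int\omega_L^2\lesssim\cI+e^{-cL}$.

Since $|\beta|\lesssim A$, \eqref{eq:I2} and \eqref{eq:M} give $|I-\omega\,\beta\cdot\xi|\lesssim L(A^2+\omega_L^2)$. With Lemma \ref{lem:Z}(i), we conclude that for a.e. $t$,
\[
|\langle\Pi,\na X\rangle-\cQ'(t)|\lesssim L\big(\cI+e^{-cL}+\sqrt\eps\big).
\]
We integrate in time, use \eqref{eq:inertia} and decrease $c$. Proposition \ref{prop:equi} follows. \qed

\section{Convergence of the flow}

\subsection{The error estimate: Theorem \ref{thm:main}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the continuous nondecreasing function
\[
\cG(t):=\cM(0)+\eps'+\int_0^t\cM\,dt'+\max_{[0,t]}|\cQ| .
\]
It is bounded by \eqref{eq:apriori}, and $\cM\lesssim\cG$ a.e. by Proposition \ref{prop:rel}. Proposition \ref{prop:equi} thus provides $c_2,C_2>0$ such that, for all $t_1\leq t_2$ and $L\geq2$,
\[
\cG(t_2)\leq\cG(t_1)+C_2L\int_{t_1}^{t_2}\cG\,dt+C_2\big(e^{-c_2L}+e^{C_2L}\cG(t_1)\big).
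\]
Set $t_*:=c_2/(2C_2)$ and $\gamma_0:=c_2/(2c_2+2C_2)$. We claim that
\begin{equation}\label{eq:step}
\cG(t_2)\leq C\,\cG(t_1)^{\gamma_0}\qquad\text{whenever }0\leq t_2-t_1\leq t_* .
\end{equation}
Define $L$ by $\cG(t_1)=e^{-(c_2+C_2)L}$. If $L<2$, then \eqref{eq:step} holds because $\cG$ is bounded. Otherwise Gronwall's lemma gives
\[
\cG(t_2)\leq Ce^{-c_2L}e^{C_2Lt_*}=Ce^{-c_2L/2},
\]
which is \eqref{eq:step}.

Applying \eqref{eq:step} $\lceil T/t_*\rceil$ times, we find $\gamma_1>0$ such that
\begin{equation}\label{eq:final}
\cM(t)\lesssim(\cM(0)+\eps')^{\gamma_1}\qquad\text{for a.e. }t\in[0,T].
\end{equation}

It remains to compare $\cM$ with $\Err$. By Lemma \ref{lem:aux}(ii) and \eqref{eq:apriori},
\begin{equation}\label{eq:EI}
\cE^\eps(\rho)-\sigma\cH^{d-1}(\Gamma)=\cI+O\big(\|\rho-\one_\Omega\|_{L^1}+\sqrt\eps\big).
\end{equation}
Hence $\cM(0)\lesssim\Err(0)+\sqrt\eps$. Next, for any $l>0$ we split $\T$ into $\{|s|<l\}$ and its complement. Since $|\chi-\one_\Omega|\leq1$,
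\[
\|\chi-\one_\Omega\|_{L^1}\lesssim l+l^{-1}(\cB+\sqrt\eps).
\]
Optimizing in $l$ and using \eqref{eq:B} gives $\|\rho-\one_\Omega\|_{L^1}\lesssim(\cM+\sqrt\eps)^{1/2}$. By \eqref{eq:EI}, $\Err+\|R\|\lesssim(\cM+\sqrt\eps)^{1/2}$. The theorem now follows from \eqref{eq:final}.
\end{proof}

\subsection{The cubic--quintic equation: Theorem \ref{thm:NLS}}
\begin{proof}[Proof of Theorem \ref{thm:NLS}]
Here $n=2$ and $\omega=\psi(1-\psi^2)$ on $[0,1]$, so $\sigma=\frac14$. Up to a translation, $\Theta(z)=(1+e^{2z})^{-1/2}$. Put $\psi=|\Psi^\eps|$, $\rho=\psi^2$ and $J=\sqrt\eps\operatorname{Im}(\overline{\Psi^\eps}\na\Psi^\eps)$. An $H^2$ solution conserves $\int\frac\eps2|\na\Psi^\eps|^2+\frac1\eps W(\rho)$. It also satisfies $\pa_t\rho+\div J=0$ and
\[
\pa_tJ+\eps\div\operatorname{Re}(\na\overline{\Psi^\eps}\otimes\na\Psi^\eps)=\na\Big(\frac\eps4\Delta\rho+\frac{W(\rho)-\rho W'(\rho)}\eps\Big).
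\]
Since $\na\Psi^\eps=0$ a.e. on $\{\Psi^\eps=0\}$, we have, as in \cite{AM},
\[
\eps\operatorname{Re}(\na\overline{\Psi^\eps}\otimes\na\Psi^\eps)=\rho u\otimes u+\eps\na\psi\otimes\na\psi\qquad\text{a.e.}
\]
Thus $(\rho,J)$ is a dissipative solution with $R=V=0$.

At $t=0$ we have $u=\na\varphi$, so $\int\rho|u-v|^2\lesssim\int_{\T\setminus\Omega(0)}\rho\lesssim\eps$. Appendix \ref{app:data} then gives $\Err(0)\lesssim\sqrt\eps$. Finally,
\[
\|J-\one_\Omega v\|_{L^1}\lesssim\sqrt\cK+\|\rho-\one_\Omega\|_{L^1}.
\]
The claim follows from Theorem \ref{thm:main} and continuity in time.
\end{proof}

\appendix
\section*{Appendix}

\section{Existence of dissipative solutions}\label{app:existence}
The following fact is not used in the proofs above. It shows that Theorem \ref{thm:main} is not vacuous.

\begin{proposition}
Assume (A1). There is $c_0>0$, depending only on $d$ and on the model, with the following property. For all $\eps,T>0$ and all data of finite energy and positive mass, there is a dissipative solution with $V=0$.
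\end{proposition}

\begin{proof}
Approximate the data by smooth positive densities and by velocities which are trigonometric polynomials, so that $(\rho,J)$ converges in $L^1$ and $\mathsf E$ converges. Let $\mathsf X_i$ be an increasing exhaustive sequence of finite-dimensional spaces of trigonometric vector fields, with the $i$-th initial velocity in $\mathsf X_i$. We look for $u_i(t)\in\mathsf X_i$ such that $\rho_i$ solves the continuity equation exactly, and the momentum equation holds when tested against $\mathsf X_i$.

The density is given by the method of characteristics, so it stays smooth and positive. A contraction argument gives a local solution, and testing with $u_i$ shows that $\mathsf E$ is conserved. The mass is conserved too, and $\rho_i$ is bounded in $L^2$. Hence, for some $c>0$ depending on the data, $\rho_i\geq c$ on a set of measure at least $c$. A nonzero trigonometric polynomial vanishes only on a null set. By compactness of the unit sphere of $\mathsf X_i$, the kinetic energy therefore controls $u_i$ in $\mathsf X_i$, and the solution is global.

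The sequence $(\rho_i,J_i)$ is bounded in $L^2\times L^{4/3}$ and weakly equicontinuous in time. A subsequence thus converges weakly, for every $t$, to some $(\rho,J)$. In the nonlocal model, $\psi_i(t)\to\psi(t)$ strongly in $H^1$ by elliptic regularity. In the local models, let $m$ denote the degree of $W$. Then $\psi_i(t)$ converges to $\rho(t)^{1/n}$ weakly in $H^1$, and strongly in every Lebesgue space with exponent below $nm$.

The only terms of \eqref{eq:weak2} and of $\mathsf E$ which may fail to converge are therefore those containing $J_i\otimes J_i/\rho_i$, $\eps\na\psi_i\otimes\na\psi_i$ and $\rho_i^m/\eps$. By convexity, along a further subsequence, their weak-$*$ limits exceed the same expressions in $(\rho,J)$ by nonnegative measures, which are matrix-valued for the first two. The defect $R$ is a fixed linear combination of these measures and of their traces. For a.e. $t$, the loss of energy is a combination of their total traces with fixed positive coefficients. This gives \eqref{eq:energy}.
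\end{proof}

\section{Well-prepared initial data}\label{app:data}
Let $\tilde\psi:=\Theta(\tilde s/\eps)$, where $\Theta$ may be replaced by any fixed translate. The coarea formula, the exponential convergence of $\Theta$ and the identity $\int_\R\omega(\Theta)^2dz=\sigma$ give
\begin{equation}\label{eq:recovery}
\int\frac{h(\tilde\psi)}\eps+\frac\eps2|\na\tilde\psi|^2\,dx=\sigma\cH^{d-1}(\Gamma(0))+O(\eps).
\end{equation}
In the local models take $\rho=\tilde\psi^n$. Then $\cE^\eps(\rho)$ is the left side of \eqref{eq:recovery}.

In the nonlocal model take $\rho=\rho_*(\tilde\psi)$, as in \cite[Section 4]{JM}. The potential $G_\eps*\rho$ minimizes $\psi\mapsto\int(\rho-\psi)^2+\eps^2|\na\psi|^2$. By \eqref{eq:hD}, $\cE^\eps(\rho)$ is therefore at most the left side of \eqref{eq:recovery}.

In both cases $\|\rho-\one_{\Omega(0)}\|_{L^1}\lesssim\eps$. Since $\cI\geq0$, \eqref{eq:EI} gives $\cE^\eps(\rho)\geq\sigma\cH^{d-1}(\Gamma(0))-C\sqrt\eps$. With $J=\rho\,v(\cdot,0)$ we obtain $\Err(0)\lesssim\sqrt\eps$.

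\end{document}
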